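\documentclass[10pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amscd,amsthm}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\disc}{disc}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{The complexity of arithmetic in a number field of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that, after a precomputation depending only on the field, the integers
of any number field can be multiplied in time almost linear in the degree. The
earlier methods that apply to all fields take at least quadratic time. We obtain
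the same bound for the Minkowski embedding and its inverse, for exact division,
and for a large class of norms.
\end{abstract}

\section{Introduction}

Let $K$ be a number field of degree $n\ge2$, with ring of integers $\OO_K$, and
let $D$ be the absolute value of its discriminant. For $x\in K$ let $\norm{x}$
be the largest absolute value of a conjugate of $x$. An integer with
$\norm{x}\le2^b$ is determined by $O(nb)$ bits, since two distinct integers
differ by at least $1$ in some embedding. It is natural to ask whether such
integers can be represented so that they can be multiplied exactly in about
$nb$ bit operations.

For fixed $K$ this follows from fast integer multiplication, so the question
concerns the dependence on $n$. The fast Fourier transform answers it for
cyclotomic fields of $2$-power conductor. Fast multiplication is also known in
other special families, such as multiquadratic fields \cite{BBVLV} and the
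abelian fields treated by Bernstein \cite{Ber}. For general $K$ there are three
standard methods (see \cite{Bel,BFH}). One can use the multiplication table of a
reduced integral basis, which has $n^3$ entries. One can pass through the matrix
of conjugates of that basis, which has $n^2$ entries. Or one can multiply
polynomials in a generator $\theta\in\OO_K$, but then each of the $n$
coefficients generally carries at least on the order of $n$ extra bits. (If $K$
is totally real, for example, then $\norm{\theta^{n-1}}\ge2^{(n-1)/2}$ for every
generator.) We know of no earlier method that applies to all fields and has
exponent less than $2$ in $n$, even with unlimited precomputation. The gap is
widest for fields of small root discriminant, such as those proposed for
cryptography by Peikert and Rosen \cite{PR}.

The field itself is known to have a much shorter description than these methods
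use. Ellenberg and Venkatesh \cite{EV} showed that it is determined, up to
bounded ambiguity, by the traces of the monomials of low degree in a few small
integers. Couveignes \cite{Cou} found equations of total length
$(\log n)^{O(1)}\log D$ for a scheme having $\operatorname{Spec}K$ as a
component, and Lemke Oliver and Thorne \cite{LOT} reduced the number of traces
needed. These papers count fields, and they do not give algorithms for computing
in them.

We show here that the exponent is $1$ for every number field. Running times are
counted in bit operations on a random access machine, and $\tilde O(Y)$ means
$O(Y(\log Y)^{O(1)})$. In this introduction the implied constants and the
algorithms depend only on $\epsilon$.

\begin{thm}\label{th:main}
Let $\epsilon>0$. For every number field $K$ of degree $n\ge2$ there are a
positive integer $Q$ with $\log Q\ll n^{\epsilon-1}\log D$, an additive map
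$c:\OO_K\to\Z^n$ with
\[
\tfrac12Q\norm{x}\le\max_j|c(x)_j|\le2Q\norm{x},
\]
and a string of $\ll n^\epsilon\log D$ bits, called the \emph{description} of
$K$, with the following property. Let $b\ge1$, and let $x,y\in\OO_K$ satisfy
$\norm{x},\norm{y}\le2^b$. Given the description, one can compute
\begin{itemize}
\item[(a)] $c(xy)$ from $c(x)$ and $c(y)$;
\item[(b)] all conjugates of $x$, to within $2^{-b}$, from $c(x)$;
\item[(c)] $c(x)$ from approximations to its conjugates with error at most
$1/(4Q)$;
\end{itemize}
deterministically, in time
\begin{equation}\label{eq:time}
\tilde O\bigl(n^\epsilon(nb+\log D)\bigr).
\end{equation}
\end{thm}

Thus $c(x)$ is the coordinate vector of $x$ in a certain $\Q$-basis of $K$, and
addition and equality testing are done coordinate by coordinate. When the root
discriminant is bounded, as in a class field tower, the description has
$O(n^{1+\epsilon})$ bits and a multiplication costs $\tilde O(n^{1+\epsilon}b)$.
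Once $b$ exceeds a suitable constant multiple of $\log(nD^{1/n})$, there are at
least $2^{nb/2}$ integers with $\norm{x}\le2^b$, by Lemma~\ref{le:cover}. In
that range no representation can improve \eqref{eq:time} by more than
$n^\epsilon$ and logarithmic factors.

The theorem says nothing about the time needed to find the description. That
time is polynomial if a basis of $K$ consisting of small integers is known; see
Remark~\ref{re:pre}.

\medskip

The same coordinates and the same description support other operations. The
first is division. Here some conjugates of the divisor may be extremely small,
so that it is not enough to divide approximations.

\begin{prop}\label{pr:div}
Let $x,z\in\OO_K$ with $x\ne0$ and $\norm{x},\norm{z}\le2^b$. Then $c(z)$ can be
computed from $c(x)$ and $c(xz)$ by a Las Vegas algorithm in expected time
\eqref{eq:time}.
\end{prop}

The second is the norm $\N(x)$, a single integer of about $nb$ bits. Bernstein
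\cite{Ber} computes norms in quasi-linear time in abelian fields of smooth
degree, and finds that the standard techniques for arbitrary fields are all at
least quadratic in $n$. For nonzero $x\in\OO_K$, let $R(x)$ be what remains of
$|\N(x)|$ after removing the primes that divide it exactly once and do not
divide $D$.

\begin{prop}\label{pr:norm}
Let $x,y\in\OO_K$ with $x\neq0$ and $\norm{x},\norm{x^{-1}},\norm{y}\le2^b$.
From $c(x)$ and $c(y)$, the rational number $\Tr(y/x)$ can be computed exactly
in deterministic time \eqref{eq:time}. If $R(x)\le2^b$, then so can $\N(x)$.
\end{prop}

In particular this covers norms that are squarefree and prime to $D$. We do not
obtain the same bound for all norms.

All of these results come from one construction. We choose a bounded number of
integers whose conjugates lie very close to a prescribed grid. The linear
systems and the polynomial system relating traces to conjugates then become
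small perturbations of the identity, and can be solved by iteration. Each step
of the iteration is a multivariate multipoint evaluation or its transpose, for
which we use the method of Kedlaya and Umans \cite{KU}.

\section{Proof of the Main Theorem}

Approximate conjugates are easy to multiply. The difficulty is that precision is
lost in doing so, and it has to be restored by using the fact that the result is
an algebraic integer. The usual way is to pair with an integral basis under the
trace form and round to the nearest integers. This is where a dense $n\times n$
matrix enters.

We pair instead with polynomials of degree about $n^{1/r}$ in $r$ integers
$\alpha_1,\dots,\alpha_r$. That the traces of such polynomials are small and
still determine the field is the idea of Ellenberg and Venkatesh \cite{EV}. Like
Lemke Oliver and Thorne \cite{LOT}, we record exactly $rn$ traces with
invertible Jacobian. In those papers the tuple is only required to avoid a
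hypersurface. We need control of condition numbers, and so we prescribe its
position.

Let $\rho_1,\dots,\rho_n$ be the embeddings of $K$ in $\C$, numbered with the
real ones first and conjugate ones adjacent, and define $\bar\jmath$ by
$\rho_{\bar\jmath}=\overline{\rho_j}$. Put $\phi(x)=(\rho_j(x))_j$ and
\[
V=\{v\in\C^n: v_{\bar\jmath}=\overline{v_j}\text{ for all }j\},
\qquad V_\Z=V\cap\Z[i]^n.
\]
Taking real and imaginary parts identifies $V_\Z$ with $\Z^n$. We write
$\norm{\cdot}$ for the maximum norm on complex vectors and for the corresponding
operator norm, so that $\norm{\phi(x)}=\norm{x}$. The plan is to find a matrix
$A$ close to the identity, and an integer $Q$, giving a commutative diagram
\begin{equation}\label{eq:diag}
\begin{CD}
\OO_K @>c>> V_\Z\\
@V\phi VV @VVV\\
V @>QA>> V
\end{CD}
\end{equation}
in which $A$ and $A^{-1}$ can be applied quickly to any precision.

Fix an integer $r\ge1$, to be chosen at the end. From now on implied constants
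may depend on $r$. Put
\[
k=\lceil n^{1/r}\rceil,\qquad d=6k,\qquad \Sigma=\{0,\dots,d-1\}^r,
\]
so that $6n\le|\Sigma|\ll n$. We write $Y\preceq Y'$ if
$Y\ll k^CY'(\log 2Y')^{C'}$, where $C'$ may depend on $r$ but $C$ is
\emph{absolute}. We use freely the quasi-linear algorithms for integers, for
univariate polynomials and power series, and for Chinese remaindering \cite{GG}.

The first lemma is due to Bayer-Fluckiger \cite{Bay}.

\begin{lem}\label{le:cover}
For every $v\in V$ there is an $x\in\OO_K$ with
$\norm{\phi(x)-v}\le\frac12\sqrt n\,D^{1/n}$.
\end{lem}

\begin{proof}
Give $V$ the Euclidean norm induced from $\C^n$. The dual of the lattice
$\phi(\OO_K)$ is the complex conjugate of the image of the inverse different. A
nonzero element of the inverse different has norm at least $1/D$ in absolute
value, so its Euclidean length is at least $\sqrt n\,D^{-1/n}$. By Banaszczyk's
transference theorem \cite{Ban}, the covering radius of a lattice of rank $n$
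times the minimum of its dual is at most $n/2$.
\end{proof}

Next we set up the grid. Let $\Gamma=\{1,\dots,k\}+\{0,i,-i\}$, a set of $3k$
Gaussian integers. The set $\Gamma^r$ contains $k^r\ge n$ real points and at
least as many pairs of conjugate nonreal points. So we may choose distinct points
$g_j=(g_{j,1},\dots,g_{j,r})\in\Gamma^r$, for $1\le j\le n$, with
$g_{\bar\jmath}=\overline{g_j}$. We take them in lexicographic order, so that
they depend only on the signature of $K$. Define
\[
L_j(X)=\prod_{s=1}^r\ \prod_{\gamma\in\Gamma\setminus\{g_{j,s}\}}
\frac{X_s-\gamma}{g_{j,s}-\gamma},
\qquad H_{j,s}(X)=(X_s-g_{j,s})L_j(X)^2 .
\]
All exponents occurring in these polynomials lie in $\Sigma$. They satisfy
\begin{equation}\label{eq:interp}
L_j(g_l)=\delta_{jl},\qquad H_{j,s}(g_l)=0,\qquad
\frac{\partial H_{j,s}}{\partial X_{s'}}(g_l)=\delta_{jl}\delta_{ss'} .
\end{equation}
The difference set $\Gamma-\Gamma$ is stable under conjugation and has fewer
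than $10k$ elements, each of modulus at most $k+1$. The product of its nonzero
elements is therefore a rational integer $\pi$ with $\log|\pi|\ll k\log k$. With
$\Pi=|\pi|^r$, both $\Pi L_j$ and $\Pi^2H_{j,s}$ have coefficients in $\Z[i]$.

For $z=(z_1,\dots,z_n)\in(\C^r)^n$ put
\[
A(z)=\bigl(L_j(z_l)\bigr)_{j,l},\qquad
F(z)=\Bigl(\sum_{l=1}^nH_{j,s}(z_l)\Bigr)_{j,s}\in(\C^r)^n,
\]
and let $J(z)$ be the Jacobian matrix of $F$. By \eqref{eq:interp} we have
$A(g)=I$, $F(g)=0$ and $J(g)=I$. Let $M=(k+2)^{6kr}$, let $\lambda$ be the least
integer with $2^\lambda\ge128rnM$, and put
\[
\eta=2^{-\lambda},\qquad U=\{z:\norm{z-g}\le\eta\}.
\]
Note that $\log_2 n\le\lambda\ll k\log k$.

\begin{lem}\label{le:near}
Let $B$ be one of $A$, $A^\top$, $J$, and let $z,z'\in U$. Then
\[
\norm{B(z)-B(z')}\le\frac{\norm{z-z'}}{8\eta},\qquad
\norm{B(z)-I}\le\frac18,\qquad \norm{B(z)^{-1}}\le\frac87 .
\]
Moreover $\norm{F(z')-F(z)-J(z)(z'-z)}\le\norm{z'-z}^2/(16\eta)$.
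\end{lem}

\begin{proof}
On the polydisc of radius $1$ about $g_l$, each linear factor in the definitions
of $L_j$ and $H_{j,s}$ has modulus at most $k+2$. So these polynomials are
bounded there by $M$. An entry of $B(z)$ has the form $h(z_l)$, where $h$ is
some $L_j$ or a first derivative of some $H_{j,s}$. By Cauchy's estimate,
$|h|\le2M$ on the polydisc of radius $1/2$ about $g_l$. The Schwarz lemma on the
polydisc of radius $1/4$ about $z_l$ then gives
$|h(z_l')-h(z_l)|\le16M\norm{z'-z}$.

A row of $B$ has at most $rn$ entries, which proves the first inequality. The
second is the case $z'=g$, and the third follows from the second. The last
assertion follows by integrating the first inequality, for $B=J$, along the
segment from $z$ to $z'$.
\end{proof}

Call a vector \emph{$t$-bit} if its entries lie in $2^{-t}\Z[i]$ and have
modulus at most $2^t$. The next lemma is the algorithm of Kedlaya and Umans
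\cite{KU}, together with its transpose; numerical versions of that algorithm are
studied in \cite{GHHKS}. We give the proof, which is short when the number of
variables is fixed.

\begin{lem}\label{le:KU}
Let $z\in(\C^r)^n$, $v\in\C^n$ and $u\in\C^\Sigma$ be $t$-bit vectors. The sums
\begin{equation}\label{eq:sums}
\sum_{l=1}^nv_lz_l^\sigma\quad(\sigma\in\Sigma),\qquad\qquad
\sum_{\sigma\in\Sigma}u_\sigma z_l^\sigma\quad(1\le l\le n)
\end{equation}
can all be computed exactly in time $\preceq nt$.
\end{lem}

\begin{proof}
Clearing denominators replaces $t$ by $O(dt)$, so we may assume that the inputs
are Gaussian integers. The outputs then have modulus at most $d^r2^{rdt}$. They
are determined by their residues modulo the primes $p\le Y$, for some $Y\ll dt$.

For each such $p$, replace the real and imaginary parts of the inputs by their
least nonnegative residues modulo $p$. This is a problem of the same kind, with
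$O(\log dt)$ in place of $t$, whose outputs are congruent modulo $p$ to those we
want. Its outputs are in turn determined by their residues modulo the primes
$p'\equiv1\pmod 4$ with $p'\le Y'$, for some $Y'\ll d\log dt$. Since
$\Z[i]/p'\cong\F_{p'}\times\F_{p'}$, we are left with at most $2YY'$ problems
over fields $\F_{p'}$. The reductions and the Chinese remaindering take time
$\preceq nt$ in all.

Over $\F_{p'}$ we find the first family of sums as follows. Make a table indexed
by $\F_{p'}^r$, and add each $v_l$ to the entry in position $z_l$. Then apply
the $d\times p'$ Vandermonde matrix along each of the $r$ axes. For the second
family, apply the transposed matrices to $u$ and read off the entries in the
positions $z_l$. Either computation takes $O((d+Y')^{r+1})$ field operations. So
the total time is $d^{r+3}t$ up to logarithmic factors, and $d^r\ll n$.
\end{proof}

Each sum in \eqref{eq:sums} has $O(n)$ terms, of degree $O(k)$ in the inputs.
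So if the inputs are arbitrary complex numbers of modulus at most $2^t$, their
first $O(kt)$ binary places give the sums to within $2^{-t}$, again in time
$\preceq nt$.

\begin{lem}\label{le:solve}
Let $t\ge\lambda$, let $z\in U$ and $v$ be $t$-bit vectors, and let $B$ be one
of $A(z)$, $A(z)^\top$, $J(z)$. In time $\preceq nt$ one can compute $F(z)$ and
$Bv$ exactly, and $B^{-1}v$ to within $2^{-t}$.
\end{lem}

\begin{proof}
The entries of $A(z)v$, $F(z)$ and $J(z)v$ are the values, on the $L_j$ or the
$H_{j,s}$, of the respective linear functionals
\[
P\mapsto\sum_lv_lP(z_l),\qquad P\mapsto\sum_lP(z_l),\qquad
P\mapsto\sum_{l,s}v_{l,s}\frac{\partial P}{\partial X_s}(z_l).
\]
At most $r$ applications of Lemma~\ref{le:KU} give the values of such a
functional on all the $X^\sigma$. The $L_j$ belong to the tensor product of $r$
families of $3k$ univariate polynomials, and so do the $H_{j,s}$ for each fixed
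$s$. We therefore obtain the required values by applying a $3k\times d$ matrix
along each axis. After multiplication by $\pi^2$, these matrices have Gaussian
integer entries of $O(k\log k)$ bits, so the cost is $\preceq nt$. To find
$A(z)^\top v$, expand $\sum_jv_jL_j$ in monomials with the transposed matrices,
and evaluate it at the $z_l$ by Lemma~\ref{le:KU}.

For the inverse we use iterative refinement. If $\norm{w}\le2$, then $Bw$ can be
found to within $2^{-\ell}$ in time $\preceq n(\ell+\lambda)$. Indeed, by
Lemma~\ref{le:near} we may first truncate $w$ and $z-g$ toward zero, to
$O(\ell+\lambda)$ binary places.

We now describe a procedure $S_\ell$ which, given $v$ with $\norm{v}\le1$,
returns $w$ with $\norm{v-Bw}\le2^{-\ell}$. Any such $w$ has $\norm{w}\le2$. For
$\ell\le8$, return $v+(I-B)v+(I-B)^2v$, computed to within $2^{-11}$. For
$\ell>8$, put $\ell'=\lceil\ell/2\rceil+2$ and compute in turn
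\[
w_1=S_{\ell'}(v),\qquad
v'\ \text{ with }\ \norm{v'-(v-Bw_1)}\le2^{-\ell-2},\qquad
w_2=S_{\ell'}(2^{\ell'-1}v').
\]
The second call is allowed because $\norm{v'}\le2^{1-\ell'}$. The vector
$w=w_1+2^{1-\ell'}w_2$ satisfies
$\norm{v-Bw}\le2^{-\ell-2}+2^{1-2\ell'}\le\frac38\cdot2^{-\ell}$, and we return
it rounded to within $2^{-\ell-2}$.

The recursion has depth at most $\log_2\ell$, and at depth $h$ there are at most
$2^h$ calls, each with parameter at most $2^{-h}\ell+5$. So $S_\ell$ takes time
$\preceq n\ell\lambda\preceq n\ell$. Finally, $2^tS_{2t+1}(2^{-t}v)$ is within
$2^{-t}$ of $B^{-1}v$.
\end{proof}

We can now choose the integers $\alpha_s$. Let $T$ be the least power of $2$
with $T\ge\sqrt n\,D^{1/n}/\eta$. For each $s$ the vector $(Tg_{j,s})_j$ lies in
$V$; let $\alpha_s\in\OO_K$ approximate it as in Lemma~\ref{le:cover}. Put
\[
a_j=T^{-1}\bigl(\rho_j(\alpha_1),\dots,\rho_j(\alpha_r)\bigr),\qquad
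Q=\Pi\,T^{3kr},\qquad q=\lceil\log_2Q\rceil .
\]
Then $\norm{a-g}\le\eta/2$ and $q\ge\lambda$. Minkowski's bound gives
$\log D\gg n$, so
\begin{equation}\label{eq:q}
nq\ll nk^2\log k+k\log D\ll k^3\log D .
\end{equation}
The polynomials $QL_j(X/T)$ and $Q^2H_{j,s}(X/T)$ have coefficients in $\Z[i]$.
Each entry of $Q^2F(a)$ is thus a $\Z[i]$-linear combination of traces of
monomials in the $\alpha_s$, and is a Gaussian integer. We define the
\emph{description} of $K$ to consist of the signature of $K$, the integer $T$,
and the vector $Q^2F(a)$. Lemma~\ref{le:near} gives $\norm{F(a)}\le1$, so the
description has $O(nq)$ bits.

The main point of the proof is that these few traces give fast access to $A(a)$
at every precision.

\begin{prop}\label{pr:key}
Let $t\ge q$, let $v\in\C^n$ be a $t$-bit vector, and let $B$ be $A(a)$ or
$A(a)^\top$. Given the description of $K$, one can compute $Bv$ and $B^{-1}v$ to
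within $2^{-t}$ in time $\preceq nt$.
\end{prop}

\begin{proof}
The description gives $F(a)$ exactly, and we recover $a$ from it by Newton's
method. Suppose that $\norm{z-a}\le\eta\delta$ with $\delta\le1/2$. Then
$z\in U$. By Lemma~\ref{le:near}, the point $z^+=z-J(z)^{-1}(F(z)-F(a))$
satisfies
\[
\norm{z^+-a}
=\bigl\lVert J(z)^{-1}\bigl(F(a)-F(z)-J(z)(a-z)\bigr)\bigr\rVert
\le\frac{\eta\delta^2}{14}.
\]
So an approximation to $z^+$ with error at most $\eta\delta^2/2$ satisfies our
hypothesis with $\delta^2$ in place of $\delta$.

Start from $z=g$ and $\delta=1/2$. After $O(\log t)$ steps we reach a point
$z\in U$ with $\norm{z-a}\le\eta\,2^{-2t}$. Each step is an application of
Lemma~\ref{le:solve} at precision $O(t)$. By Lemma~\ref{le:near}, replacing $a$
by $z$ changes $Bv$ and $B^{-1}v$ by less than $2^{-t-1}$. One more application
of Lemma~\ref{le:solve} finishes the proof.
\end{proof}

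\begin{proof}[Proof of Theorem~\ref{th:main}]
For $x\in\OO_K$ define $c(x)=QA(a)\phi(x)$. Its $j$th entry is
\[
\sum_{l=1}^n\rho_l(x)\,QL_j(a_l),
\]
which is a $\Z[i]$-linear combination of the rational integers
$\Tr(x\alpha_1^{\sigma_1}\cdots\alpha_r^{\sigma_r})$. The polynomials $L_j$ and
$L_{\bar\jmath}$ have conjugate coefficients, so $c(x)\in V_\Z$. This gives the
diagram \eqref{eq:diag}. Lemma~\ref{le:near} shows that
$\frac78Q\norm{x}\le\norm{c(x)}\le\frac98Q\norm{x}$. Identifying $V_\Z$ with
$\Z^n$ loses at most a factor $\sqrt2$, and the inequalities in the theorem
follow.

Put $t=b+q$. We apply Proposition~\ref{pr:key} at precision $O(t)$. Part (b)
follows from $\phi(x)=Q^{-1}A(a)^{-1}c(x)$. For (c), if
$\norm{v-\phi(x)}\le1/(4Q)$ then $\norm{QA(a)v-c(x)}\le9/32$. So it suffices to
compute $QA(a)v$ to within $1/8$ and round. For (a), use (b) to find the
conjugates of $x$ and $y$ to within $2^{-t-4}$. Their products are within
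$1/(4Q)$ of the conjugates of $xy$, and (c) gives $c(xy)$.

All three computations take time $\preceq n(b+q)$. It remains to choose $r$. By
\eqref{eq:q} and the inequality $k\le2n^{1/r}$, a running time
$\preceq n(b+q)$ is
\[
\tilde O\bigl(n^{(C+3)/r}(nb+\log D)\bigr)
\]
for an absolute constant $C$. We take $C$ large enough to cover the finitely
many algorithms of Section~\ref{se:more} as well, and choose
$r\ge(C+3)/\epsilon$. This gives \eqref{eq:time}. The bounds on $\log Q$ and on
the length of the description then follow from \eqref{eq:q}.
\end{proof}

One may think of $c(x)/Q$ as a fixed-point approximation to the conjugates of
$x$. Ordinary rounding gives such an approximation too, but it is not additive,
and it gives no quick way to recover the discarded digits. Here the rounding is
carried out by the linear map $A(a)$, which moves the whole lattice
$\phi(\OO_K)$ into $Q^{-1}V_\Z$ and can be undone.

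\section{Proof of the Bounds for Division and Norms}\label{se:more}

We keep the notation above, and assume that the description of $K$ is given.
Integers of $K$ are input and output through their coordinates. Both
propositions rest on arithmetic modulo an element of $\OO_K$. The first step is
a fast form of Babai's rounding \cite{Bab}.

\begin{lem}\label{le:red}
Let $t\ge q$, and let $x,y\in\OO_K$ with $x\ne0$ and
$\norm{x},\norm{x^{-1}},\norm{y}\le2^t$. In time $\preceq nt$ one can find
$y'\in\OO_K$ with $y'\equiv y\pmod{x}$ and $\norm{y'}\le2Q\norm{x}$.
\end{lem}

\begin{proof}
For $u\in V_\Z$, the polynomial $\sum_ju_jQL_j(X/T)$ has coefficients in $\Z[i]$
and is fixed by conjugation, so its coefficients lie in $\Z$. Its value $w_u$ at
$(\alpha_1,\dots,\alpha_r)$ therefore lies in $\OO_K$, and
$\phi(w_u)=QA(a)^\top u$. In particular $A(a)^\top$ maps $V$ onto $V$.

Use Theorem~\ref{th:main}(b) and Proposition~\ref{pr:key} to compute the vector
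$Q^{-1}(A(a)^\top)^{-1}\phi(y/x)\in V$ to within $1/4$. Rounding gives a
$u\in V_\Z$ at distance at most $1$ from that vector, so that
$\norm{w_u-y/x}\le\frac98Q$. We obtain $c(w_u)$ from Proposition~\ref{pr:key}
and Theorem~\ref{th:main}(c), and return $y'=y-xw_u$.
\end{proof}

The next lemma adapts the reduction used in \cite{KU} for modular composition
and power projection.

\begin{lem}\label{le:pow}
Let $t,x,y$ be as in Lemma~\ref{le:red}, and let $\theta\in\OO_K$ with
$\norm{\theta}\le2^t$. In time $\preceq nt$ one can compute
\begin{itemize}
\item[(i)] the numbers $\Tr(y\theta^e/x)$ modulo $\Z$, to within $2^{-2t}$, for
all $0\le e<6n$;
\item[(ii)] an integer congruent to $G(\theta)$ modulo $x$, for a given
$G\in\Z[X]$ of degree less than $n$ with coefficients at most $2^t$ in absolute
value.
\end{itemize}
\end{lem}

\begin{proof}
By repeated squaring, with Lemma~\ref{le:red} applied after each multiplication,
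find $\theta_1,\dots,\theta_r\in\OO_K$ such that
\[
\theta_s\equiv\theta^{d^{s-1}}\pmod x,\qquad \norm{\theta_s}\le2^{2t+1}.
\]
This takes $O(\log n)$ multiplications and reductions at precision $O(t)$. Put
$z_l=(\rho_l(\theta_1),\dots,\rho_l(\theta_r))$.

Every $e<6n$ can be written as $\sum_s\sigma_sd^{s-1}$ with $\sigma\in\Sigma$.
Then $\theta^e\equiv\theta_1^{\sigma_1}\cdots\theta_r^{\sigma_r}\pmod x$, and so
\[
\Tr(y\theta^e/x)\equiv\sum_{l=1}^n\rho_l(y/x)\,z_l^\sigma\pmod{\Z}.
\]
Compute the $z_l$ and the $\rho_l(y/x)$ to $O(kt)$ binary places. Part (i) now
follows from Lemma~\ref{le:KU} and the comment after it.

For (ii), replace each $X^e$ in $G$ by the corresponding monomial
$X_1^{\sigma_1}\cdots X_r^{\sigma_r}$. The value of the resulting polynomial at
$(\theta_1,\dots,\theta_r)$ is congruent to $G(\theta)$, and its conjugates have
modulus $2^{O(kt)}$. We find them to within $1/(4Q)$ by Lemma~\ref{le:KU}, and
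apply Theorem~\ref{th:main}(c).
\end{proof}

\subsection{Exact division}

When the modulus is a rational integer, Lemma~\ref{le:pow} lets us pass between
our coordinates and the usual polynomial ones. Recovering polynomials from
projections of powers in this way is a standard technique; see Shoup \cite{Sho}.

\begin{lem}\label{le:mod}
Let $t\ge q$, and let $m\le2^t$ be a power of a given prime $p>n$. Let
$\theta\in\OO_K$ have characteristic polynomial $f$, with $\norm{\theta}\le2^t$.
Then $f\bmod m$ can be computed in time $\preceq nt$. If $f\bmod p$ is
squarefree, then $X\mapsto\theta$ defines an isomorphism
\[
(\Z/m)[X]/(f)\longrightarrow\OO_K/m\OO_K .
\]
This map can be evaluated in time $\preceq nt$, and so can its inverse at any
$y\in\OO_K$ with $\norm{y}\le2^t$.
\end{lem}

\begin{proof}
Lemma~\ref{le:pow}(i), with $x=m$, gives the residues $\Tr(y\theta^e)\bmod m$
exactly. For $y=1$ these are the power sums of the roots of $f$. Since
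$1,\dots,n$ are invertible modulo $m$, a power series exponential gives
$f\bmod m$.

If $f\bmod p$ is squarefree, then $\Z[\theta]$ has finite index prime to $p$ in
$\OO_K$, and the map is an isomorphism. It is evaluated by
Lemma~\ref{le:pow}(ii). For the inverse, write
\[
\sum_{e\ge0}\Tr(y\theta^e)X^{-e-1}
=\sum_{l=1}^n\frac{\rho_l(y)}{X-\rho_l(\theta)}=\frac{G(X)}{f(X)} .
\]
The polynomial $G\in\Z[X]$ is obtained from $f$ and the first $n$ traces by one
multiplication, and $G(\theta)=yf'(\theta)$. So the preimage of $y$ is $G/f'$.
We invert $f'$ by a gcd computation modulo $p$ followed by Hensel lifting.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:div}]
Put $\theta=\sum_s(4k)^{s-1}\alpha_s$. The Gaussian integers
$\sum_s(4k)^{s-1}g_{j,s}$ are distinct, and $\rho_j(\theta)/T$ differs from the
$j$th of them by at most $(4k)^r\eta<1/2$. So $\theta$ has distinct conjugates.
Also $\log\norm{\theta}\ll q$. The proof of Proposition~\ref{pr:key}
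approximates $a$, and hence $\phi(\theta)$, so we can find $c(\theta)$ in time
$\preceq nq$.

Let $f$ be the characteristic polynomial of $\theta$. The nonzero integer
$\N(x)\disc f$ has $O(n^2(b+q))$ bits. Let $Y$ be a large constant multiple of
$n^2(b+q)$. By Chebyshev's estimate, at least half the primes $p\in(Y,2Y]$ do
not divide this integer. Choose such a prime $p$ at random from the whole
interval, and let $m$ be its least power exceeding $2^{b+2}Q$.

Apply Lemma~\ref{le:mod} with $t=O(b+q)$. If $f\bmod p$ is not squarefree, or if
the image of $x$ in $\F_p[X]/(f)$ is not a unit, choose another prime. This
happens with probability at most $1/2$. Otherwise divide the image of $xz$ by
that of $x$ in $(\Z/m)[X]/(f)$, and map the quotient back to an integer
$z'\equiv z\pmod m$. Then $c(z')\equiv c(z)\pmod m$, because $c$ is additive on
$\OO_K$. The entries of $c(z)\in\Z^n$ are less than $m/2$ in absolute value, so
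this congruence determines them.
\end{proof}

\subsection{Traces of fractions and norms}

The number $\Tr(y/x)$ may have a denominator of $nb$ bits, and computing each
conjugate to that precision would take time $n^2b$. We compute its binary digits
in separate blocks instead, each at low precision, as in the digit extraction of
Bailey, Borwein and Plouffe \cite{BBP}. The argument is an arithmetic analogue
of the computation of generic bivariate resultants by power projection
\cite{HL,Vil}. Its last step, finding most of a determinant as a denominator, is
familiar from \cite{ABM}.

\begin{proof}[Proof of Proposition~\ref{pr:norm}]
We may assume that $b$ is an integer. Put $t=b+q$ and $\xi=\Tr(y/x)$. Since
$\N(x)/x\in\OO_K$, the denominator of $\xi$ divides $\N(x)$ and is at most
$2^{nt}$. Apply Lemma~\ref{le:pow}(i) with $\theta=2^t$. It gives numbers
$\xi_e\in[0,1)$, for $0\le e\le3n$, such that
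\[
|2^{te}\xi-m_e-\xi_e|\le2^{-2t}
\]
for certain integers $m_e$. We find $m_0$ by summing approximations to the
conjugates of $y/x$. The integer $m_{e+1}-2^tm_e$ differs from
$2^t\xi_e-\xi_{e+1}$ by at most $2^{-t}+2^{-2t}<1/2$, so it is found by
rounding. Adding these integers with the appropriate shifts gives $m_{3n}$, in
time $\tilde O(nt)$. Now
\[
|\xi-2^{-3nt}m_{3n}|\le2^{1-3nt}<\tfrac12\,2^{-2nt}.
\]
Only one fraction of denominator at most $2^{nt}$ satisfies this inequality, and
the fast continued fraction algorithm \cite{Sch} finds it in time
$\tilde O(nt)$. This proves the first assertion.

Now take $y=1$, and let $\nu$ be the denominator of $\Tr(1/x)$. Let $p\nmid D$
be a prime dividing $\N(x)$ exactly once. Then exactly one prime $\mathfrak p$
above $p$ divides $x$. It does so to the first power, and
$K_{\mathfrak p}=\Q_p$. So the local trace of $1/x$ at $\mathfrak p$ has
valuation $-1$, while the local traces at the other primes above $p$ are
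integral. Hence $p\mid\nu$.

It follows that $\N(x)/\nu$ is an integer of absolute value at most
$R(x)\le2^b$. It is therefore determined by $\nu$ and an approximation to
$\N(x)$ with relative error $2^{-b-2}$. Since $\norm{x^{-1}}\le2^b$, we obtain
such an approximation by multiplying the conjugates of $x$ in floating point
with $O(t)$ bits. The total time is $\preceq nt$, which gives \eqref{eq:time}.
\end{proof}

\begin{rem}[Finding the description]\label{re:pre}
The field entered the construction only through Lemma~\ref{le:cover}. Suppose
that $K$ is given by a defining polynomial, together with $n$ linearly
independent integers $\beta_j$ with $\norm{\beta_j}\le W$. Rounding coordinates
in this basis approximates any point of $V$ to within $nW/2$. Taking
$T\ge nW/\eta$, we can then find the $\alpha_s$ and the description in
polynomial time, and our bounds hold with $n\log2W$ in place of $\log D$. This
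applies, for instance, to a tower of quadratic extensions given by small
integral generators, whose products form such a basis.

Some input of this kind is needed for our construction. From the description one
can compute the integers $w_u$ of Lemma~\ref{le:red}, and these include $n$
linearly independent ones with $\norm{w_u}\le2Q$. So finding the description
solves an approximate short vector problem in $\OO_K$. We do not know how to do
this in polynomial time in general.
\end{rem}

\begin{rem}[General norms]
The last proof uses the hypothesis on $R(x)$ only to bound $\N(x)/\nu$. The
integer $\nu$ divides the exponent of the group $\OO_K/x\OO_K$, whose order is
$|\N(x)|$. So the method gives little when this group is far from cyclic.
Whether every norm can be computed in almost linear time remains open.
\end{rem}

\begin{thebibliography}{99}

\bibitem{ABM} J. Abbott, M. Bronstein and T. Mulders.
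Fast deterministic computation of determinants of dense matrices.
{\em Proc. ISSAC 1999}, 197--204.

\bibitem{Bab} L. Babai.
On Lov\'asz' lattice reduction and the nearest lattice point problem.
{\em Combinatorica} 6 (1986), 1--13.

\bibitem{BBP} D. Bailey, P. Borwein and S. Plouffe.
On the rapid computation of various polylogarithmic constants.
{\em Math. Comp.} 66 (1997), 903--913.

\bibitem{Ban} W. Banaszczyk.
New bounds in some transference theorems in the geometry of numbers.
{\em Math. Ann.} 296 (1993), 625--635.

\bibitem{BBVLV} J. Bauch, D. J. Bernstein, H. de Valence, T. Lange and
C. van Vredendaal. Short generators without quantum computers: the case of
multiquadratics. {\em Proc. EUROCRYPT 2017}, 27--59.

\bibitem{Bay} E. Bayer-Fluckiger.
Upper bounds for Euclidean minima of algebraic number fields.
{\em J. Number Theory} 121 (2006), 305--323.

\bibitem{Bel} K. Belabas.
Topics in computational algebraic number theory.
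{\em J. Th\'eor. Nombres Bordeaux} 16 (2004), 19--63.

\bibitem{Ber} D. J. Bernstein.
Fast norm computation in smooth-degree Abelian number fields.
{\em ANTS XV}, 2022.

\bibitem{BFH} J.-F. Biasse, C. Fieker and T. Hofmann.
On the computation of the HNF of a module over the ring of integers of a number
field. {\em J. Symbolic Comput.} 80 (2017), 581--615.

\bibitem{Cou} J.-M. Couveignes.
Enumerating number fields. {\em Ann. of Math.} 192 (2020), 487--497.

\bibitem{EV} J. S. Ellenberg and A. Venkatesh.
The number of extensions of a number field with fixed degree and bounded
discriminant. {\em Ann. of Math.} 163 (2006), 723--741.

\bibitem{GG} J. von zur Gathen and J. Gerhard.
{\em Modern Computer Algebra}, 3rd ed. Cambridge University Press, 2013.

\bibitem{GHHKS} S. Ghosh, P. Harsha, S. Herdade, M. Kumar and R. Saptharishi.
Fast numerical multivariate multipoint evaluation. arXiv:2304.01191.

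\bibitem{HL} J. van der Hoeven and G. Lecerf.
Fast computation of generic bivariate resultants.
{\em J. Complexity} 62 (2021), 101499.

\bibitem{KU} K. S. Kedlaya and C. Umans.
Fast polynomial factorization and modular composition.
{\em SIAM J. Comput.} 40 (2011), 1767--1802.

\bibitem{LOT} R. J. Lemke Oliver and F. Thorne.
Upper bounds on number fields of given degree and bounded discriminant.
{\em Duke Math. J.} 171 (2022), 3077--3087.

\bibitem{PR} C. Peikert and A. Rosen.
Lattices that admit logarithmic worst-case to average-case connection factors.
{\em Proc. STOC 2007}, 478--487.

\bibitem{Sch} A. Sch\"onhage.
Schnelle Berechnung von Kettenbruchentwicklungen.
{\em Acta Informatica} 1 (1971), 139--144.

\bibitem{Sho} V. Shoup.
Fast construction of irreducible polynomials over finite fields.
{\em J. Symbolic Comput.} 17 (1994), 371--391.

\bibitem{Vil} G. Villard.
Elimination ideal and bivariate resultant over finite fields.
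{\em Proc. ISSAC 2023}.

\end{thebibliography}

\end{document}
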